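\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{\bf Remarks}

\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{On the irrationality exponent of~$\zeta(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the irrationality exponent of $\zeta(3)$ is less than $4.8$. The best estimate known so far was $5.5138\dots$, essentially due to Rhin and Viola (2001). The proof arranges hypergeometric linear forms in $1$ and $\zeta(3)$ in a Hankel determinant of growing order. This gives integer polynomials which are very small on a disc around $\zeta(3)$ and have no zero of multiplicity greater than three.
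\end{abstract}

\maketitle

\section{Introduction}

The number $\zeta(3)=\sum_{m\ge1}m^{-3}$ was shown to be irrational by Ap\'ery \cite{Apery} in 1978, and his argument also limits the quality of its rational approximations. For a real irrational $\xi$, let $\mu(\xi)$ denote the irrationality exponent, that is, the least upper bound of those $\mu$ for which $|\xi-a/q|\le q^{-\mu}$ holds for infinitely many fractions $a/q$. Ap\'ery's approximations give $\mu(\zeta(3))\le13.41782\dots$\,. Dvornicich and Viola \cite{DV} lowered this to $12.74359\dots$, and Hata \cite{Hata} later reached $7.377956\dots$\,. In 2001, Rhin and Viola \cite{RV} found a group of order $1920$ acting on a family of triple integrals and deduced that
$$
\mu(\zeta(3))<5.513891.
$$
Since then the estimate has moved only in the fifth decimal place: Niedbala Giraudin \cite{NG} recently perturbed their parameters and obtained $\mu(\zeta(3))<5.51388$. The expected value of the exponent is~$2$. This value has now been established for $\pi$ \cite{OpenAI} and for the logarithms of positive rationals other than~$1$ \cite{LJZ}, by arguments that rely on the exponential function.

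\medskip
In this paper we prove the following estimate.

\begin{theorem}\label{th}
We have $\mu(\zeta(3))<4.8$. In particular,
$$
\biggl|\zeta(3)-\frac aq\biggr|>q^{-24/5}
$$
for all integers $a$ and all sufficiently large integers $q$.
\end{theorem}

The conjectured equality $\mu(\zeta(3))=2$ remains open.

\medskip
Each of the earlier bounds comes from one sequence of linear forms in $1$ and $\zeta(3)$. We use many forms at once. They belong to the hypergeometric family of Gutnik \cite{Gutnik} and Nesterenko \cite{Nest}, whose version with general parameters was studied by Zudilin \cite{Zu04}. We replace $\zeta(3)$ in these forms by an indeterminate $X$ and take a Hankel determinant $\Delta_n(X)$ of order~$6n$. It is a polynomial of degree $6n$, and for suitable rationals $\Omega_n>0$ and a suitable real $\lambda$ it satisfies
\begin{gather*}
\Omega_n\Delta_n(X)\in\Z[X],
\qquad
\lim_{n\to\infty}\frac{\log(n^{-36n^2}\Omega_n)}{n^2}=194.4831\dots,
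\\
\limsup_{n\to\infty}\frac1{n^2}\log\max_{|X-\zeta(3)|\le e^{-\lambda n}}\bigl|n^{36n^2}\Delta_n(X)\bigr|<-194.9-\frac54\lambda.
\end{gather*}
A difference equation shows that $\Delta_n$ cannot vanish to order greater than $3$ at a rational point, and Theorem~\ref{th} follows. The number $24/5$ is the quotient of $6$ by~$5/4$; the value of $\lambda$ is not needed.

Hankel determinants of linear forms were proposed as a tool for zeta values by Zudilin \cite{Zu17}. Fauzan \cite{Fauzan} combined a prime-by-prime normalisation of such determinants with estimates of logarithmic energy in his proof of the irrationality of $\zeta(5)$, and we follow this general scheme. The construction closest to ours is that of Lai \cite{Lai}, who proved the linear independence of $1$, $\zeta(3)$ and $\zeta(4)$ by means of determinants built from $R(t)t^{i+j}$, where $R$ is a quotient of Pochhammer symbols. First-order difference equations for the weights are used by Fischler, Lai, Sprang and Zudilin \cite[\S\,5.1]{FLSZ} to prove that Hankel determinants do not vanish, and our Proposition~\ref{prop-mult} is of the same nature. What we need in addition is a bound for the determinant on a whole disc around $\zeta(3)$, and denominators accurate enough to compete with \cite{RV}. For the latter we give the two factors of $R$ slightly different parameters, a device familiar from \cite{Hata,RV}. Our choice leads to a closed formula for the denominators, and no permutation group is required.

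\medskip
In \S\,\ref{HD} we collect some facts from potential theory, construct the determinants, and establish their arithmetic and asymptotic properties. In \S\,\ref{DP} we bound the multiplicities of their zeros and derive Theorem~\ref{th}.

\section{Hypergeometric determinants}\label{HD}

Throughout, $(t)_m=t(t+1)\dotsb(t+m-1)$, $x_+=\max\{x,0\}$, $H_k^{(s)}=\sum_{\ell=1}^k\ell^{-s}$, and $D_m$ is the least common multiple of $1,\dots,m$. For a prime $p$ and a polynomial with rational coefficients, $\ord_p$ means the least $p$-adic order of a coefficient.

\subsection{Logarithmic energy}

In this subsection and in the energy estimates below, measures are positive, compactly supported and of finite logarithmic energy. For such a measure $\nu$ and a continuous real function $f$, put
$$
\cI_f(\nu)=\iint\log|\tau-\tau'|\,\d\nu(\tau)\,\d\nu(\tau')+\int f\,\d\nu.
$$
The following results are classical. They can be found in \cite[\S\S\,I.1, III.1 and IV.1]{ST}, with the weight $e^{f/(2m)}$; part (c) is due to Mhaskar and Saff \cite{MS}.

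\begin{lemma}\label{pot}
Let $\Sigma\subset\CC$ be a closed set of positive capacity, let $f$ be continuous on $\Sigma$ with $f(\tau)/\log|\tau|\to-\infty$ as $\tau\to\infty$, and let $m>0$.
\begin{enumerate}
\item[(a)] On the set of measures of mass $m$ carried by $\Sigma$, the functional $\cI_f$ is concave and attains its maximum $\cI_f^*$.
\item[(b)] We have
$$
\lim_{N\to\infty}\frac{m^2}{N^2}\log\max_{\tau_1,\dots,\tau_N\in\Sigma}\,
\prod_{i<j}|\tau_i-\tau_j|^2\prod_{i}e^{(N-1)f(\tau_i)/m}=\cI_f^*.
$$
\item[(c)] Suppose that $\Sigma=\R$ and $f=-V$, where $V$ is even and $yV'(y)$ is continuous, positive and increasing for $y>0$. Then the maximising measure is carried by $[-b,b]$ whenever
\begin{equation}\label{MRS}
\frac1{2\pi}\int_0^\pi b\cos\theta\cdot V'(b\cos\theta)\,\d\theta\ge m.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{lemma}\label{cheb}
Let $V$, $b$ and $m$ be as in Lemma~\textup{\ref{pot}(c)}, and suppose that $V(b\cos\theta)=\sum_{k\ge0}v_k\cos2k\theta$ with $\sum|v_k|<\infty$. Then every measure $\nu$ of mass $m$ on $\R$ satisfies
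\begin{equation}\label{eq-cheb}
\cI_{-V}(\nu)\le m^2\log\frac b2-mv_0+\frac14\sum_{k\ge1}kv_k^2.
\end{equation}
In particular, if $f(x)\le M-\frac12\kappa(x-x_0)^2$ on the support of $\nu$, with $\kappa>0$, then
\begin{equation}\label{eq-gauss}
\cI_f(\nu)\le mM+m^2\biggl(\frac12\log\frac m\kappa-\frac34\biggr).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\nu$ is the maximising measure, so that it is carried by $[-b,b]$. Write $y=b\cos\theta$ and $c_j=\int\cos j\theta\,\d\nu$. The expansion
$$
\log|b\cos\theta-b\cos\theta'|=\log\frac b2-2\sum_{j\ge1}\frac{\cos j\theta\cos j\theta'}j
$$
gives
$$
\cI_{-V}(\nu)=m^2\log\frac b2-2\sum_{j\ge1}\frac{c_j^2}j-mv_0-\sum_{k\ge1}v_kc_{2k}.
$$
Now drop the terms with odd $j$ and use $-c^2/k-vc\le kv^2/4$. For \eqref{eq-gauss}, translate by $x_0$ and take $V(y)=\kappa y^2/2$ and $b^2=4m/\kappa$; then $v_0=v_1=m$ and the other $v_k$ vanish.
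\end{proof}

\subsection{Construction of linear forms in $1$ and $\zeta(3)$}

Let $n$ be a positive integer and $N=6n$. With the step functions
$$
\chi_1=\one_{[1,12)}-\one_{[-5,0)},
\qquad
\chi_2=\one_{[1,11)}-\one_{[-4,0)}
$$
we associate the rational functions $R_\ell(t)=\prod_{k\in\Z}(t-k)^{-\chi_\ell(k/n)}$, that is,
$$
R_1(t)=\frac{(t+1)_{5n}}{(t-12n+1)_{11n}},
\qquad
R_2(t)=\frac{(t+1)_{4n}}{(t-11n+1)_{10n}},
$$
and we set $R=R_1R_2$. The function $R$ has degree $-2N$. Its zeros and poles are at integers~$k$. The zeros are simple for $-5n\le k<-4n$ and double for $-4n\le k<0$; the poles are double for $n\le k<11n$ and simple for $11n\le k<12n$. The numbers
$$
\rho_k=\bigl((t-k)^2R(t)\bigr)\big|_{t=k},\qquad n\le k<11n,
$$
all have the same sign, namely $(-1)^{12n-1-k}(-1)^{11n-1-k}=(-1)^n$.

If $P\in\Q[t]$ has degree at most $2N-2$, then $F=RP$ is $O(t^{-2})$ at infinity. Hence
$$
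F(t)=\sum_{k=n}^{12n-1}\biggl(\frac{A_k}{(t-k)^2}+\frac{B_k}{t-k}\biggr)
\qquad\text{with}\quad\sum_kB_k=0,
$$
where $A_k=\rho_kP(k)$ for $k<11n$ and $A_k=0$ otherwise. Define
\begin{equation}\label{eq-L}
L_X(F)=\sum_{k=n}^{12n-1}\bigl(2A_k(X-H_k^{(3)})+B_kH_k^{(2)}\bigr)\in\Q+\Q X.
\end{equation}

\begin{lemma}\label{barnes}
For $\deg P\le2N-2$ we have
\begin{multline}\label{eq-int}
L_X(RP)=\frac1{2\pi i}\int_{-4n-i\infty}^{-4n+i\infty}\biggl(\frac\pi{\sin\pi t}\biggr)^2R(t)P(t)\,\d t
\\
+2(X-\zeta(3))\sum_{k=n}^{11n-1}\rho_kP(k).
\end{multline}
\end{lemma}

\begin{proof}
This is the computation of \cite{Nest}. Owing to the double zeros of $R$, the integrand is holomorphic in the strip $-4n-1<\Re t<0$. We move the line to $\Re t=-1/2$ and close it on the left. The first term on the right of \eqref{eq-int} becomes
$$
\sum_{m\le-1}F'(m)=\sum_k\bigl(2A_k(\zeta(3)-H_k^{(3)})-B_k(\zeta(2)-H_k^{(2)})\bigr),
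$$
which equals $L_{\zeta(3)}(F)$ because $\sum_kB_k=0$.
\end{proof}

Our main objects are the Hankel matrix and its determinant
$$
M_n(X)=\bigl(L_X(R(t)t^{i+j})\bigr)_{0\le i,j<N},
\qquad
\Delta_n(X)=\det M_n(X)\in\Q[X].
$$
The coefficient of $X$ in $M_n(X)$ is the matrix of the quadratic form $2\sum_k\rho_kP(k)^2$ on polynomials of degree less than $N$. This form is definite, since there are $10n\ge N$ nodes. Therefore $\Delta_n$ has degree exactly~$N$.

\subsection{Arithmetic of the determinants}

Put
\begin{equation}\label{eq-gamma}
\gamma=\frac{473}2-796\log2+90\log3+75\log5+121\log11=194.4831\dotsc.
\end{equation}

\begin{proposition}\label{prop-arith}
There are positive rational numbers $\Omega_n$ such that $\Omega_n\Delta_n\in\Z[X]$ and
$$
\log\Omega_n=36n^2\log n+\gamma n^2+o(n^2)\qquad\text{as}\;n\to\infty.
$$
\end{proposition}

We begin with a rough estimate, which suffices for small primes.

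\begin{lemma}\label{small}
Uniformly in the prime $p$, for $n\ge2$,
$$
\ord_p\Delta_n\ge-\frac{36n^2}{p-1}-O(n\log n).
$$
\end{lemma}

\begin{proof}
For $0\le i,j<N$ consider
$$
f_i(t)=\frac{(11n-1)!}{(5n+i)!}\,R_1(t)(t+5n+1)_i,
\qquad
g_j(t)=\frac{(10n-1)!}{(4n+j)!}\,R_2(t)(t+4n+1)_j.
$$
These functions vanish at infinity and have only simple poles. Their residues at $t=k$ are the integers
$$
\pm\binom{k+5n+i}{k}\binom{11n-1}{k-n}
\quad\text{and}\quad
\pm\binom{k+4n+j}{k}\binom{10n-1}{k-n}.
$$
Multiplying the two partial fraction expansions, we see that $F=f_ig_j$ has $A_k\in\Z$ and $D_{12n}B_k\in\Z$. Thus $D_{12n}^3L_X(f_ig_j)\in\Z[X]$. On the other hand,
$$
\det\bigl(L_X(f_ig_j)\bigr)=\Delta_n(X)\prod_{i=0}^{N-1}\frac{(11n-1)!\,(10n-1)!}{(5n+i)!\,(4n+i)!}.
$$
Since $\ord_pk!=k/(p-1)+O(\log n)$ for $k\le16n$, the last product has $p$-adic order $N(N-1)/(p-1)+O(n\log n)$. Also $\ord_pD_{12n}^{3N}=O(n\log n)$.
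\end{proof}

Assume from now on that $p^2>17n$. Then no two distinct zeros or poles of $R$ are congruent modulo $p^2$. For $0\le c<p$ put
$$
u_\ell(c)=\sum_{k\equiv c\;(\mathrm{mod}\;p)}\chi_\ell(k/n),
\qquad
u(c)=u_1(c)+u_2(c),
$$
so that $u(c)$ is the number of poles minus the number of zeros of $R$ in the class of $c$, counted with multiplicity. Let $L_X^{(c)}$ be the part of the sum \eqref{eq-L} in which $k\equiv c\pmod p$. Choose an integer $k_c\equiv c\pmod p$ and set
$$
G_c(i,j)=L_X^{(c)}\bigl(R(t)(t-k_c)^{i+j}\bigr),\qquad 0\le i,j<N.
$$

Let $F=R(t)(t-k_c)^r$ and let $k\equiv c\pmod p$ be a pole of $R$. Substitute $t=k+pT$. A linear factor $t-k'$ of $R$ becomes a unit of $\Z_p[[T]]$ if $k'\not\equiv k$, it becomes $p$ times a unit if $k'\equiv k$ and $k'\ne k$, and it becomes $pT$ if $k'=k$. So $F(k+pT)\in p^{r-u(c)}T^{-2}\Z_p[[T]]$, whence
\begin{equation}\label{eq-AB}
\ord_pA_k\ge r-u(c)+2,
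\qquad
\ord_pB_k\ge r-u(c)+1.
\end{equation}
As $\ord_pH_k^{(s)}\ge-s$ for $k<p^2$, we obtain
\begin{equation}\label{eq-G}
\ord_pG_c(i,j)\ge i+j-u(c)-1.
\end{equation}

\begin{lemma}\label{weights}
Suppose that real numbers $w_{c,i}$ satisfy
\begin{equation}\label{eq-w}
\ord_pG_c(i,j)\ge-\tfrac12(w_{c,i}+w_{c,j})\qquad\text{for all}\;c,i,j.
\end{equation}
Then, for every real $s$,
$$
-\ord_p\Delta_n\le sN+\sum_{c,i}(w_{c,i}-s)_+.
$$
\end{lemma}

\begin{proof}
Expanding the monomials $t^i$ in powers of $t-k_c$, we get $M_n=EGE^{\mathsf T}$, where $E$ is an integer matrix of size $N\times pN$ and $G$ is block diagonal with blocks $G_c$. By the Cauchy--Binet formula, $\Delta_n$ is an integer combination of minors $\det G_{I,J}$ of order $N$. By \eqref{eq-w}, such a minor has $p$-adic order at least $-\frac12(\sum_Iw_{c,i}+\sum_Jw_{c,i})$. Each of the two sums has $N$ terms, and $w\le s+(w-s)_+$.
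\end{proof}

Define integers $\eta_d$ by
$$
\eta_4=\eta_6=\eta_{10}=\eta_{12}=1,\qquad\eta_5=\eta_{11}=2,\qquad\eta_1=-4,\qquad\eta_{16}=-2,
$$
with $\eta_d=0$ for the other $d$, and note that $\sum_d\eta_dd^2=72$. With $S(m)=\prod_{k<m}k!=\prod_{0\le i<j<m}(j-i)$, put
$$
\Psi_n=\prod_dS(dn)^{\eta_d}.
$$
For $p^2>17n$ we have
\begin{equation}\label{eq-Psi}
\ord_p\Psi_n=\sum_{j\ge1}\sum_d\eta_d\,(dn-jp)_+.
\end{equation}

\begin{lemma}\label{large}
If $p^2>17n$, then $\ord_p(\Psi_n\Delta_n)\ge-n\,\omega(p/n)$, where
$$
\omega(x)=\begin{cases}
26&\text{if }x\le8,\\
42-2x&\text{if }8<x\le\frac{17}2,\\
(10-x)_++2(11-x)_++(12-x)_++2(16-x)_+&\text{if }x>\frac{17}2.
\end{cases}
$$
\end{lemma}

\begin{proof}
\emph{The case $p\le8n$.} By \eqref{eq-G} we may take $w_{c,i}=u(c)+1-2i$. For every integer $u$ we have $\sum_{i\ge0}(u-1-2i)_+\le\lfloor u^2/4\rfloor$. The difference $u_1(c)-u_2(c)$ is the number of integers congruent to $c$ in $[11n,12n)$ minus the number of those in $[-5n,-4n)$. The two intervals have the same length, so this difference is $0$ or $\pm1$. Hence $\lfloor u(c)^2/4\rfloor=u_1(c)u_2(c)$, and Lemma~\ref{weights} with $s=2$ gives
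$$
-\ord_p\Delta_n\le12n+\sum_cu_1(c)u_2(c)=12n+n\sum_{j\in\Z}C(jp/n),
$$
where $C(y)=\int_\R\chi_1(x)\chi_2(x+y)\,\d x$. Here $C(0)=14$ and
$$
C(y)+C(-y)=\sum_d\eta_d\,(d-y)_+\qquad\text{for}\;y\ge0.
$$
Indeed, both sides are continuous, piecewise linear and zero for large $y$. A jump $\epsilon$ of $\chi_1$ at $\alpha$ and a jump $\epsilon'$ of $\chi_2$ at $\beta\ne\alpha$ change the slope of the left-hand side by $-\epsilon\epsilon'$ at $y=|\alpha-\beta|$. The jumps of $\chi_1$ are $-1,1,1,-1$ at $-5,0,1,12$, those of $\chi_2$ are $-1,1,1,-1$ at $-4,0,1,11$, and collecting the pairs gives the numbers $\eta_d$. In view of \eqref{eq-Psi}, we conclude that $-\ord_p\Delta_n\le26n+\ord_p\Psi_n$.

\emph{The case $p>8n$.} The only possible poles in the class of $c$ are $c$ and $c+p$, and the sums $H_c^{(s)}$ are $p$-integral. If $c+p\ge12n$, then $c$ is the only possible pole. In that case $A_c$ and $B_c$ are $p$-integral as well, and we take $w_{c,i}=0$ for all~$i$.

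Otherwise $c+p$ is a pole of order $e\in\{1,2\}$, and we choose $k_c=c+p$. If $i+j\ge e$, then $R(t)(t-k_c)^{i+j}$ is regular at $c+p$, so \eqref{eq-AB} improves \eqref{eq-G} to
\begin{equation}\label{eq-G2}
\ord_pG_c(i,j)\ge i+j-u(c)+1\qquad\text{for}\;i+j\ge e.
\end{equation}
We take $w_{c,i}=0$ for $i\ge2$ and the following values for $i=0,1$:
$$
\begin{array}{l|c|cc}
\text{class}&u(c)\le{}&w_{c,0}&w_{c,1}\\\hline
e=2,\ c<n&2&3&1\\
e=2,\ c\ge n&4&5&3\\
e=1,\ c<n&1&2&0\\
e=1,\ c\ge n&3&4&0
\end{array}
$$
Condition \eqref{eq-w} follows from \eqref{eq-G} when $i+j<e$. When $i+j\ge e$, the right-hand side of \eqref{eq-G2} is nonnegative, except possibly for $i+j=e$ in the second and fourth rows. There it is at least $-1$, while $w_{c,i}+w_{c,j}\ge4$. So \eqref{eq-w} holds throughout, and Lemma~\ref{weights} with $s=0$ gives
\begin{equation}\label{eq-W0}
-\ord_p\Delta_n\le2(10n-p)_++4(11n-p)_++2(12n-p)_+.
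\end{equation}

For $8n<p\le17n/2$ we can do a little better. The first two rows account for $n$ and $10n-p$ classes, the third is empty, and the fourth consists of the classes $11n-p\le c<12n-p$. Of the latter, the $17n-2p$ classes with $c\ge p-5n$ contain the zero $c-p$ of $R$. They have $u(c)\le2$, so that $w_{c,0}=3$ is admissible for them. With $s=1$ we get
\begin{equation}\label{eq-W1}
\begin{split}
-\ord_p\Delta_n&\le6n+2n+6(10n-p)+3(2p-16n)+2(17n-2p)\\
&=54n-4p.
\end{split}
\end{equation}
Finally, for $p>8n$ formula \eqref{eq-Psi} reads
$$
\ord_p\Psi_n=(10n-p)_++2(11n-p)_++(12n-p)_+-2(16n-p)_+.
$$
Subtracting this from \eqref{eq-W1} and \eqref{eq-W0} gives the last two cases of the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop-arith}}]
Uniformly in $p$ we have $\ord_p\Psi_n=36n^2/(p-1)+O(n\log n)$. By Lemma~\ref{small}, there is a positive integer $K_n=O(n\log n)$ such that $\ord_p(\Psi_n\Delta_n)\ge-K_n$ for every prime~$p$. Put
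$$
\Omega_n=\Psi_n\prod_{p^2\le17n}p^{K_n}\prod_{p^2>17n}p^{n\omega(p/n)}.
$$
The exponents are integers, and $\Omega_n\Delta_n\in\Z[X]$ by Lemma~\ref{large}. The first product is $e^{o(n^2)}$. By the prime number theorem, the logarithm of the second is asymptotic to
$$
n^2\int_0^{16}\omega(x)\,\d x=\biggl(208+\frac{51}4+\frac{279}4\biggr)n^2=\frac{581}2\,n^2.
$$
From $\log S(m)=\frac12m^2\log m-\frac34m^2+O(m\log m)$ we obtain
$$
\log\Psi_n=36n^2\log n+\biggl(\frac12\sum_d\eta_dd^2\log d-54\biggr)n^2+o(n^2).
$$
Adding these contributions gives the constant \eqref{eq-gamma}.
\end{proof}

\subsection{Asymptotics of the determinants}

\begin{proposition}\label{prop-asym}
There is a real number $\lambda$ such that
$$
\limsup_{n\to\infty}\frac1{n^2}\log\max_{\substack{X\in\CC\\|X-\zeta(3)|\le e^{-\lambda n}}}\bigl|n^{36n^2}\Delta_n(X)\bigr|<-194.9-\frac54\lambda.
$$
\end{proposition}

After the substitution $t=n\tau$, the two terms of \eqref{eq-int} are carried by the line $\Gamma=-4+i\R$ and by the segment $J=[1,11]$. On $\Sigma=\Gamma\cup J$ define
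$$
\varphi(\tau)=-\int_\R\bigl(\chi_1(x)+\chi_2(x)\bigr)\log|\tau-x|\,\d x-2\pi|\Im\tau|.
$$
For real $x$ this is
\begin{equation}\label{eq-phi}
\varphi(x)=12+\sum_{\beta\in\{-5,-4,11,12\}}(x-\beta)\log|x-\beta|-2x\log|x|-2(x-1)\log|x-1|.
\end{equation}
On the line we write $\varphi(-4+iy)=\varphi(-4)-U(y)$. The function $U$ is even, $U(0)=0$, and differentiation under the integral sign gives
\begin{equation}\label{eq-U}
U'(y)=\frac\pi2+\arctan y+2\arctan\frac y4+2\arctan\frac y5-\arctan\frac y{15}-\arctan\frac y{16}
\end{equation}
for $y>0$. In particular, $U(y)\ge\pi|y|/2$.

For $0\le m\le6$, let $\mathcal E(m)$ be the supremum of $\cI_\varphi(\nu)$ over the measures $\nu$ on $\Sigma$ with $\nu(J)=m$ and $\nu(\Gamma)=6-m$. By Lemma~\ref{pot}(a), the function $\mathcal E$ is finite and concave. For this reason it will be enough to estimate one of its values.

\begin{lemma}\label{energy}
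We have $\mathcal E(5/4)<-194.9$.
\end{lemma}

\begin{proof}
Let $\nu=\nu_0+\nu_1$, where $\nu_0$ has mass $19/4$ on $\Gamma$ and $\nu_1$ has mass $5/4$ on $J$. We regard $\nu_0$ as a measure in the real variable $y=\Im\tau$.

\emph{Separating the two parts.} Put $h(y)=y^2/150$ for $y^2\le150$ and $h(y)=2|y|/\sqrt{150}-1$ otherwise. For $a>0$ we have
$$
\log(a+y^2)\le\log150-1+\frac a{150}+h(y).
$$
If $y^2\le150$, this is the inequality $\log z\le z-1$ for $z=(a+y^2)/150$. If $y^2>150$, use $\log(a+y^2)\le\log y^2+a/y^2$ and the same inequality for $z=|y|/\sqrt{150}$. Taking $a=(x+4)^2$ and integrating against $\nu_0\times\nu_1$, we get
\begin{equation}\label{eq-split}
\cI_\varphi(\nu)\le\frac{19}4\varphi(-4)+\frac{95}{16}(\log150-1)+\cI_\psi(\nu_1)+\cI_{-V}(\nu_0),
\end{equation}
where
$$
\psi(x)=\varphi(x)+\frac{19}{600}(x+4)^2,
\qquad
V(y)=U(y)-\frac54h(y).
$$
Since $\varphi(-4)=12-48\log2-15\log3-5\log5=-45.7974\dots$,
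\begin{equation}\label{eq-n1}
\frac{19}4\varphi(-4)<-217.53
\qquad\text{and}\qquad
\frac{95}{16}(\log150-1)<23.82.
\end{equation}

\emph{The segment.} Let $1<x<11$ and $z=x-\frac12$. By \eqref{eq-phi} and the Cauchy--Schwarz inequality,
\begin{align*}
-\psi''(x)
&=\frac2x+\frac2{x-1}+\frac1{11-x}+\frac1{12-x}-\frac1{x+4}-\frac1{x+5}-\frac{19}{300}
\\
&\ge\frac4z+\frac2{11-z}-\frac2{z+9/2}-\frac{19}{300}
\\
&\ge\frac4z+\frac2{11-z}-2\biggl(\frac{(3/5)^2}z+\frac{(2/5)^2}{9/2}\biggr)-\frac{19}{300}
\\
&\ge\frac{(\sqrt{82/25}+\sqrt2\,)^2}{11}-\frac{16}{225}-\frac{19}{300}=0.811\ldots>\frac45.
\end{align*}
Hence $\psi(x)\le\psi(8)+\psi'(8)(x-8)-\frac25(x-8)^2$ on $J$. Here
$$
\psi(8)=10.3684\dots,
\qquad
\psi'(8)=\log\frac{117}{196}+\frac{19}{25}=0.2440\dots,
$$
so the maximum of this parabola is less than $10.406$. By \eqref{eq-gauss} with $m=5/4$ and $\kappa=4/5$,
\begin{equation}\label{eq-n2}
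\cI_\psi(\nu_1)\le\frac54\cdot10.406+\frac{25}{16}\biggl(\log\frac54-\frac34\biggr)<12.19.
\end{equation}

\emph{The line.} We first check that $yV'(y)$ increases from $0$ for $y>0$. The derivative of $y\arctan(y/d)$ is $g(y/d)$, where $g(z)=\arctan z+z/(1+z^2)$ is positive and increasing. So the two negative terms of \eqref{eq-U} are outweighed by the term $2\arctan(y/5)$, and $(yU')'\ge\pi/2$. The function $yh'$ is continuous, with piecewise derivative at most $4/\sqrt{150}$, and $5/\sqrt{150}<\pi/2$. Thus Lemma~\ref{cheb} applies to $V$.

Take $b=17/5$. Write \eqref{eq-U} as $\sum_d\epsilon_d\arctan(y/d)$, the constant $\pi/2$ corresponding to $d=0$, and put
$$
s_d=\frac{\sqrt{d^2+b^2}-d}b,
\qquad
r_d=-d\log(1-s_d^2),
\qquad
p_j=\sum_d\epsilon_ds_d^{\,j},
$$
with $r_0=0$. Rounded to five decimals, the values are
$$
\begin{array}{c|cccccc}
d&0&1&4&5&15&16\\\hline
\epsilon_d&1&1&2&2&-1&-1\\
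s_d&1&0.74824&0.36758&0.30779&0.11191&0.10508\\
r_d&0&0.82066&0.58063&0.49764&0.18906&0.17764
\end{array}
$$
and
$$
p_1=2.88198,\qquad p_3=1.57399,\qquad p_5=1.25345,\qquad p_7=1.13364.
$$
Since $b/d=2s_d/(1-s_d^2)$, we have the Fourier series
$$
\arctan\frac{b\cos\theta}d=2\sum_{j\ge0}\frac{(-1)^js_d^{2j+1}}{2j+1}\cos(2j+1)\theta,
$$
which for $d=0$ is that of $\frac\pi2\operatorname{sign}\cos\theta$. Moreover $\frac54h(b\cos\theta)=\frac{b^2}{240}(1+\cos2\theta)$. Therefore the left-hand side of \eqref{MRS} equals
$$
\frac{bp_1}2-\frac{b^2}{240}=4.851\ldots>\frac{19}4.
$$
Multiplying the Fourier series by $-b\sin\theta$ and integrating, we find that for $k\ge1$ the coefficient of $\cos2k\theta$ in $U(b\cos\theta)$ is
$$
(-1)^{k-1}\frac b{2k}\biggl(\frac{p_{2k-1}}{2k-1}+\frac{p_{2k+1}}{2k+1}\biggr).
$$
The constant term is $bp_1-\sum_d\epsilon_dr_d$: as functions of $b$, both vanish at $b=0$ and have derivative $p_1$. The coefficients $v_k$ of $V(b\cos\theta)$ are obtained by subtracting $b^2/240$ for $k=0$ and $k=1$. This gives
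$$
v_0=7.1400\dots,\quad v_1=5.7431\dots,\quad v_2=-0.6590\dots,\quad v_3=0.2338\dotsc.
$$
For $j\ge7$ we have $0<p_j\le1+s_1^7+2s_4^7+2s_5^7<1.14$. Hence $|v_k|<7.752/(4k^2-1)$ for $k\ge4$, and
$$
\sum_{k\ge4}kv_k^2<\frac{7.752^2}8\sum_{k\ge4}\biggl(\frac1{(2k-1)^2}-\frac1{(2k+1)^2}\biggr)=\frac{7.752^2}{392}<0.154.
$$
Now \eqref{eq-cheb} yields
\begin{equation}\label{eq-n3}
\begin{split}
\cI_{-V}(\nu_0)&\le\frac{361}{16}\log1.7-\frac{19}4\cdot7.14\\
&\qquad+\frac{5.744^2+2\cdot0.66^2+3\cdot0.234^2+0.154}4<-13.39.
\end{split}
\end{equation}
Substituting \eqref{eq-n1}--\eqref{eq-n3} into \eqref{eq-split}, we obtain
\[
\mathcal E(5/4)\le-217.53+23.82+12.19-13.39=-194.91.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop-asym}}]
As $\mathcal E$ is concave, there is a real $\lambda$ such that $\mathcal E(m)\le\mathcal E(\frac54)+\lambda(m-\frac54)$ on $[0,6]$. The function $f=\varphi-\lambda\one_J$ is continuous on $\Sigma$, because $\Gamma$ and $J$ are disjoint closed sets. For measures of mass $6$ we then have
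\begin{equation}\label{eq-max}
\cI_f^*=\sup_{0\le m\le6}\bigl(\mathcal E(m)-\lambda m\bigr)=\mathcal E(\tfrac54)-\tfrac54\lambda.
\end{equation}

By Lemma~\ref{barnes}, the entries of $M_n(X)$ are the moments of a complex measure $\varpi$ carried by the line $n\Gamma$ and by the integers in $nJ$. Heine's formula gives
\begin{equation}\label{eq-heine}
\Delta_n(X)=\frac1{N!}\int\dotsi\int\prod_{i<j}(t_i-t_j)^2\,\d\varpi(t_1)\dotsb\d\varpi(t_N).
\end{equation}
To estimate $\varpi$, compare the sums of $\log|t-k|$ that make up $\log|R(t)|$ with the corresponding integrals, omitting the index $k=\Re t$. The summands are monotone on either side of that index, so the error is $O(\log(n+|t|))$. On the line, the omitted factor is controlled by
$$
\biggl|\frac{t+4n}{\sin\pi t}\biggr|^2\ll(1+|\Im t|)^2e^{-2\pi|\Im t|},
$$
and at a double pole it is absent from $\rho_k$. Consequently, for $|X-\zeta(3)|\le e^{-\lambda n}$ the density of $|\varpi|$, with respect to arc length on the line and counting measure on the poles, is at most
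$$
n^{-12n}e^{nf(t/n)}(n+|t|)^{C}
$$
with an absolute constant $C$.

Write $n=(N-1)/6+1/6$. The total mass of $e^{f(t/n)/6}(n+|t|)^C$ is $n^{O(1)}$, since $U(y)\ge\pi|y|/2$. So \eqref{eq-heine} implies
$$
|\Delta_n(X)|\le n^{N(N-1)-12nN+O(n)}\max_{\tau_1,\dots,\tau_N\in\Sigma}\,\prod_{i<j}|\tau_i-\tau_j|^2\prod_ie^{(N-1)f(\tau_i)/6}.
$$
By Lemma~\ref{pot}(b) with $m=6$, the right-hand side is $n^{-36n^2}\exp(n^2\cI_f^*+o(n^2))$. It remains to apply \eqref{eq-max} and Lemma~\ref{energy}.
\end{proof}

\section{Diophantine properties of $\zeta(3)$}\label{DP}

A rational approximation to $\zeta(3)$ may happen to be a zero of $\Delta_n$. The next statement shows that this does no harm.

\begin{proposition}\label{prop-mult}
Every real zero of $\Delta_n$ has multiplicity at most~$3$.
\end{proposition}

\begin{proof}
Let $\xi\in\R$. We have $M_n(X)=M_n(\xi)+(X-\xi)B$, where both matrices are real symmetric and $B$ is definite. They can be diagonalised simultaneously by a congruence. So all zeros of $\Delta_n$ are real, and the multiplicity of $\xi$ equals $\dim\ker M_n(\xi)$. Assume that this dimension is at least~$4$.

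For any $P\in\CC[t]$, let $\Lambda(P)$ be the right-hand side of \eqref{eq-int} at $X=\xi$; the integral converges whatever the degree of $P$. By our assumption, there is a nonzero polynomial $g$ of degree $r\le N-4$ such that $\Lambda(g(t)t^i)=0$ for $0\le i<N$. Consider the formal series
$$
Y(z)=\Lambda\biggl(\frac1{z-t}\biggr)=\sum_{i\ge0}\Lambda(t^i)z^{-i-1}.
$$
The conditions on $g$ say that $g(z)Y(z)=g^*(z)+O(z^{-N-1})$ for some polynomial $g^*$. Thus
\begin{equation}\label{eq-T}
T(z)=Y(z)-\frac{g^*(z)}{g(z)}=O(z^{-N-1-r}).
\end{equation}

The function $R$ satisfies $\sigma_0(t+1)R(t+1)=\sigma_1(t)R(t)$, where
\begin{align*}
\sigma_0(t)&=t^2(t-n)^2,\\
\sigma_1(t)&=(t+5n+1)(t+4n+1)(t-11n+1)(t-12n+1).
\end{align*}
For a polynomial $P$ put $F=\sigma_0RP$, so that
$$
F(t+1)-F(t)=R(t)\bigl(\sigma_1(t)P(t+1)-\sigma_0(t)P(t)\bigr).
$$
The integral of this difference against $(\pi/\sin\pi t)^2$ along $\Re t=-4n$ is zero, because $(\pi/\sin\pi t)^2F(t)$ is holomorphic for $-4n\le\Re t\le-4n+1$. The sum over $k\in\Z$ of the coefficients of $(t-k)^{-2}$ in the difference is zero as well. Therefore
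$$
\Lambda\bigl(\sigma_1(t)P(t+1)-\sigma_0(t)P(t)\bigr)=0\qquad\text{for all}\;P\in\CC[t].
$$
We apply this to the coefficients of the expansion of $1/(z+1-t)$ in powers of $1/z$. As $(\sigma_1(z)-\sigma_1(t))/(z-t)$ and $(\sigma_0(z+1)-\sigma_0(t))/(z+1-t)$ are polynomials, we find that
$$
\sigma_0(z+1)Y(z+1)-\sigma_1(z)Y(z)\in\CC[z].
$$
It follows that
$$
g(z)g(z+1)\bigl(\sigma_0(z+1)T(z+1)-\sigma_1(z)T(z)\bigr)
$$
is a polynomial. By \eqref{eq-T} it is $O(z^{r+3-N})=O(1/z)$, so it vanishes. Hence $T(z)/R(z)$ is a formal Laurent series in $1/z$ invariant under $z\mapsto z+1$, that is, a constant. In particular, $Y$ is a rational function.

Let $g_1$ be a denominator of $Y$. Then $\Lambda(g_1P)=0$ for all $P\in\CC[t]$. Put $g_2(t)=g_1(t)\prod_{k=n}^{11n-1}(t-k)$. The finite sum in $\Lambda(g_2P)$ vanishes, so
$$
\int_{-4n-i\infty}^{-4n+i\infty}\biggl(\frac\pi{\sin\pi t}\biggr)^2R(t)g_2(t)P(t)\,\d t=0\qquad\text{for all}\;P\in\CC[t].
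$$
On this line the function $(\pi/\sin\pi t)^2R(t)g_2(t)$ is continuous and decays exponentially. Its Fourier transform is thus analytic near the real axis, and all its derivatives at the origin are zero. The function must then vanish identically, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{th}}]
By Proposition~\ref{prop-arith}, the polynomial $Q_n=\Omega_n\Delta_n$ has integer coefficients, and its degree is $6n$. Since $\gamma<194.5$, Propositions~\ref{prop-arith} and~\ref{prop-asym} show that, for all large $n$,
\begin{equation}\label{eq-Q}
|Q_n(X)|\le\exp\biggl(-\biggl(\frac54\lambda+\frac25\biggr)n^2\biggr)
\qquad\text{whenever}\quad|X-\zeta(3)|\le e^{-\lambda n}.
\end{equation}
The leading coefficient of $Q_n$ is a nonzero integer. Cauchy's inequality for this coefficient gives $6\lambda\ge\frac54\lambda+\frac25$, so that $\lambda>0$.

Let $\mu>0$, and suppose that $|\zeta(3)-a/q|\le q^{-\mu}$ has solutions with arbitrarily large~$q$. For such a solution put
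$$
n=\biggl\lfloor\frac{\mu\log q}\lambda\biggr\rfloor-1.
$$
Then $\log q=\lambda n/\mu+O(1)$ and $|\zeta(3)-a/q|\le e^{-\lambda(n+1)}$. So \eqref{eq-Q} holds on the disc with centre $a/q$ and radius $(1-e^{-\lambda})e^{-\lambda n}$. By Proposition~\ref{prop-mult}, there is $j\in\{0,1,2,3\}$ for which $q^{6n}Q_n^{(j)}(a/q)$ is a nonzero integer. Cauchy's inequality on that disc now gives
$$
1\le q^{6n}\bigl|Q_n^{(j)}(a/q)\bigr|\le\exp\biggl(\biggl(\frac{6\lambda}\mu-\frac54\lambda-\frac25\biggr)n^2+O(n)\biggr).
$$
Letting $q$, and with it $n$, tend to infinity, we obtain $6\lambda/\mu\ge\frac54\lambda+\frac25$. Therefore
\[
\mu(\zeta(3))\le\frac{6\lambda}{\frac54\lambda+\frac25}<\frac{24}5.
\qedhere
\]
\end{proof}

\begin{remarks}
The proof shows more generally that $\mu(\zeta(3))<6/m$ for every $m\in(0,6)$ with $\mathcal E(m)+\gamma<0$. The parameters of $R$ were kept small so that all the constants can be checked by hand, and the straight contour in \eqref{eq-int} was chosen for convenience. We do not claim that either choice is optimal.
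\end{remarks}

\end{document}
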